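\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\ep}{\epsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\title[Two or infinitely many periodic orbits near an equilibrium]{Two or infinitely many periodic orbits near a Hamiltonian equilibrium point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Near a nondegenerate minimum of a Hamiltonian with two degrees of freedom, each energy surface carries two or infinitely many periodic orbits. Grotta-Ragazzo, Liu and Salom\~ao gave sufficient conditions on the Birkhoff-Gustavson normal form for the second alternative. We find the optimal condition, for all frequencies and without symmetry assumptions. The Taylor series forces infinitely many periodic orbits at every small energy if and only if it is not formally conjugate to a series whose level sets are standard ellipsoids. For real-analytic Hamiltonians we also settle this exceptional case, with no arithmetic hypothesis, and so determine the number of periodic orbits on every small energy surface. We give an application to the H\'enon-Heiles family.
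\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $H$ be a smooth Hamiltonian with two degrees of freedom and a nondegenerate minimum. In suitable canonical coordinates $z_j=x_j+iy_j$,
\begin{equation}\label{H1}
H=H_2+\Oc_3,\qquad H_2=\alpha_1I_1+\alpha_2I_2,\qquad I_j=\tfrac12|z_j|^2,\qquad \alpha_1,\alpha_2>0,
\end{equation}
where $\Oc_n$ stands for terms of order at least $n$ at the origin. For small $E>0$, the component $\Sigma_E$ of $H^{-1}(E)$ near the origin is a strictly convex three-sphere. It contains at least two periodic orbits by Weinstein \cite{We}, and two or infinitely many by Hofer, Wysocki and Zehnder \cite{HWZ}. Our aim is to read from the Taylor series of $H$ which alternative holds.

Grotta-Ragazzo, Liu and Salom\~ao \cite{GLS} approached this question through a theorem of Hryniewicz, Momin and Salom\~ao \cite{HMS}. That theorem yields infinitely many periodic orbits from a Hopf link whose rotation numbers satisfy the non-resonance condition $(\rho_1-1)(\rho_2-1)\ne1$. Theorems 1.1--1.3 of \cite{GLS} list conditions on a few normal form coefficients under which such a link exists for every small $E$. When $\alpha_2/\alpha_1$ is an integer, they also require an invariant plane or a $\Z_p$-symmetry.

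Other obstructions to having only two orbits come from the identities for actions, rotation numbers and volume proved by Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CGHHL}. These were applied to the isosceles three-body problem in \cite{HLOQS}. Ferreira and Miranda \cite{FM} showed that a flow with two orbits, close to an ellipsoid and with a uniformly Diophantine action ratio, is that of an ellipsoid. In the opposite direction, R\"ussmann \cite{Ru} and Bruno \cite{Br} proved that an analytic $H$ whose normal form is a series in $H_2$ can be normalized analytically, provided that the frequencies satisfy Bruno's arithmetic condition.

\subsection{Main results}
We call $H$ \emph{formally ellipsoidal} if a formal real symplectic change of coordinates takes its Taylor series to a series $h(I_1,I_2)$ satisfying
\begin{equation}\label{ell}
h=a_1(h)I_1+a_2(h)I_2,\qquad a_j\in\R[[E]],\quad a_j(0)=\alpha_j .
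\end{equation}
Formally, the level $h=E$ is then an ellipsoid with frequency ratio
$$\theta(E):=a_2(E)/a_1(E).$$

\begin{thm}\label{thm1}
Let $H$ be a smooth Hamiltonian as in \eqref{H1}.
\begin{itemize}
\item[(i)] If $H$ is not formally ellipsoidal, then $\Sigma_E$ contains infinitely many periodic orbits for every sufficiently small $E>0$.
\item[(ii)] If $H$ is formally ellipsoidal, then some smooth Hamiltonian with the same Taylor series has exactly two periodic orbits on $\Sigma_E$ for all but countably many small $E>0$.
\end{itemize}
\end{thm}

By (ii), every condition on Taylor coefficients that forces infinitely many periodic orbits at all small energies implies the hypothesis of (i). The next theorem makes this hypothesis explicit. For a function $h(u,v)$, put
$$\Dc(h):=h_{uu}h_v^2-2h_{uv}h_uh_v+h_{vv}h_u^2 .$$
A linear change of the variables multiplies $\Dc(h)$ by a positive constant.

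\begin{thm}\label{thm2}
Let $\Gamma$ be a formal Birkhoff-Gustavson normal form of $H$.
\begin{itemize}
\item[(i)] If $\alpha_2/\alpha_1\notin\Q$, so that $\Gamma=h(I_1,I_2)$, then $H$ is formally ellipsoidal if and only if $\Dc(h)=0$.
\item[(ii)] Let $\alpha_2/\alpha_1\in\Q$. If $\Gamma$ is a series in $H_2$, then $H$ is formally ellipsoidal. Otherwise, let $K$ be the first homogeneous term of $\Gamma$ that is not a constant times a power of $H_2$. Then $H$ is formally ellipsoidal if and only if all of the following hold:
\begin{itemize}
\item[(a)] $K=H_2^k\mathcal Q$ for some $k\ge1$ and some quadratic form $\mathcal Q$;
\item[(b)] $\Gamma$ is congruent to a polynomial in $H_2$ modulo $H_2^k$;
\item[(c)] the second normal form $h(I_1,I_2)$ of section \ref{second} satisfies $\Dc(h)=0$.
\end{itemize}
\end{itemize}
\end{thm}

For analytic Hamiltonians we obtain a complete answer.

\begin{thm}\label{thm3}
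Let $H$ be real-analytic and formally ellipsoidal. Then the series $\theta$ converges, and the following holds for every sufficiently small $E>0$.
\begin{itemize}
\item[(i)] If $\theta(E)$ is rational, every orbit in $\Sigma_E$ is periodic.
\item[(ii)] If $\theta(E)$ is irrational, $\Sigma_E$ contains exactly two periodic orbits.
\end{itemize}
\end{thm}

Thus, for any analytic $H$, the small energies with exactly two periodic orbits are none, all, or all outside a countable dense set. Theorem \ref{thm3} includes the case where $\theta$ is a constant violating Bruno's condition, which the convergence theorems of \cite{Ru,Br} do not cover.

\begin{rem}
Theorem \ref{thm1} does not produce a non-resonant Hopf link, and in this generality there may be none. Take $H=H_2+I_1^2I_2^2$ with $\alpha_2/\alpha_1\notin\Q$. Then $\Dc(H)\neq0$. The two coordinate circles satisfy $(\rho_1-1)(\rho_2-1)=1$, and all other periodic orbits of small energy are nontrivial torus knots.
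\end{rem}

Our periodic orbits come from Moser's twist theorem and the Poincar\'e-Birkhoff theorem. Asselle and Benedetti \cite{AB} used this classical combination for magnetic flows at every low speed, leaving aside the case of an isochronous averaged system. Here that case is controlled by a rigidity result for polynomials on the reduced spaces, Proposition \ref{rigid}.

For constant irrational $\theta$ we prove almost reducibility, a strategy known for quasi-periodic cocycles \cite{El,HY}. Avila and Krikorian have announced almost reducibility for smooth pseudo-rotations close to a rotation, see \cite{BZ}. There the absence of further periodic orbits is a hypothesis, whereas we must deduce it from formal data. We do so by continuing analytically in the energy the moments of the averaged Hamiltonian.

Section \ref{normal} sets up the normal forms. In section \ref{twist} we show that they have a twist whenever the conditions of Theorem \ref{thm2} fail. In section \ref{orbits} we pass to $H$ and prove Theorems \ref{thm1} and \ref{thm2}. Theorem \ref{thm3} is proved in section \ref{analytic}, and section \ref{HH} treats the H\'enon-Heiles family. The appendix contains the proof of Proposition \ref{rigid}.

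\section{Birkhoff-Gustavson normal forms}\label{normal}

For every $N$, an analytic symplectic change of coordinates tangent to the identity gives $H=H_N+\Oc_{N+1}$, where the polynomial $H_N$ commutes with $H_2$ \cite{Gu,GLS}. The $H_N$ are the truncations of a formal series $\Gamma$. If $\alpha_2/\alpha_1\notin\Q$, then $\Gamma$ is a uniquely determined series in $I_1,I_2$.

\begin{lem}\label{lines}
If $h\in\R[[I_1,I_2]]$ starts with $H_2$ and $\Dc(h)=0$, then $h$ satisfies \eqref{ell}.
\end{lem}

\begin{proof}
Solve $h=E$ for $I_2$ as a series in $(E,I_1)$. Its second derivative in $I_1$ is $-\Dc(h)/h_{I_2}^3=0$. Hence $I_2=b_0(E)-b_1(E)I_1$, with $b_0=E/\alpha_2+\cdots$ and $b_1(0)=\alpha_1/\alpha_2$. Take $a_2=E/b_0$ and $a_1=b_1a_2$.
\end{proof}

\subsection{Resonant monomials}
Suppose that $\alpha_1/\alpha_2=p/q$ in lowest terms. Put
$$r=p+q,\qquad J=H_2,\qquad t=I_1,\qquad \sigma=z_2^p\bar z_1^q .$$
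Then
$$\sigma\bar\sigma=\Pi(J,t):=(2t)^q\big(2(J-\alpha_1t)/\alpha_2\big)^p .$$
The functions $t,\sigma$ describe the quotient of a level of $J$ by the flow of $J$. The reduced symplectic form is a constant multiple of
$$\omega=dt\wedge d\sigma/\sigma .$$
Write $\sigma^{[n]}=\sigma^n$ for $n\ge0$ and $\sigma^{[n]}=\bar\sigma^{-n}$ for $n<0$. The monomials $J^at^b\sigma^{[n]}$ with $a,b\ge0$ form a basis of the polynomials commuting with $J$. To each monomial we attach
$$e=b+|n|r/2\qquad\text{and the \emph{weight}}\qquad a+e,$$
which is half its degree. We shall also allow $a<0$. The span of these more general monomials is closed under Poisson brackets, and its elements are smooth off the origin.

\subsection{The second normal form}\label{second}
Assume condition (a) of Theorem \ref{thm2}. The form $\mathcal Q$ commutes with $J$. If $r\geq3$, it is a combination of $J$ and $t$. If $r=2$, it is Hermitian, and becomes such a combination after a unitary change of coordinates. Collecting all powers of $J$ in $f(J)$, we get
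\begin{equation}\label{split}
\Gamma=f(J)+\beta J^k(t+R),\qquad \beta\ne0,
\end{equation}
where the monomials of $R$ satisfy $a\ge-k$, $e\ge1$ and $a+e>1$. Condition (b) says that none of them has $a<0$.

The bracket with $t$ multiplies $J^at^b\sigma^{[n]}$ by $\pm iqn$. We can therefore remove the monomials with $n\ne0$ from $t+R$, one weight at a time. Each step is the time-one map of a real function $\chi$, which is a finite sum of monomials of a common weight larger than $1$. These maps preserve $J$. They turn $t+R$ into a series $g(J,t)$, and $\Gamma$ into the \emph{second normal form}
$$h=f(J)+\beta J^kg(J,t).$$
In general $\chi$ and $h$ involve negative powers of $J$. Under (b) they do not, and $h\in\R[[I_1,I_2]]$ is then formally conjugate to $\Gamma$. By Lemma \ref{lines}, the conditions in Theorem \ref{thm2} are thus sufficient for $H$ to be formally ellipsoidal.

\section{Twist for the normal form}\label{twist}

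Let $H^\ep(z)=\ep^{-2}H(\ep z)$, so that $\Sigma_{\ep^2}$ corresponds to $\{H^\ep=1\}$. Error terms $O(\ep^n)$ are understood with all derivatives on compact sets. We say that $H$ \emph{has a twist} if there are an integer $\ell\ge1$, an open set $V\subset\R^2$, symplectic embeddings $\Xi_\ep:V\times\mathbb T^2\to\R^4$ and functions $h_\ep:V\to\R$, smooth in $\ep\geq0$, such that
\begin{equation}\label{tw}
H^\ep\circ\Xi_\ep(A,\phi)=h_\ep(A)+O(\ep^{\ell+1}),\qquad \Dc(h_\ep)=\ep^\ell D+O(\ep^{\ell+1}),
\end{equation}
and $D\neq0$ at some point of $\{h_0=1\}$.

The resonant cases rest on the following fact, proved in the appendix. Here $\omega/dK$ is the $1$-form on the level curves of $K$ defined by $\omega=dK\wedge(\omega/dK)$.

\begin{prop}\label{rigid}
Let $\Pi(t)$ be a real polynomial of degree $r\geq2$, with negative leading coefficient if $r=2$. On $Y=\C\times\C^*$ consider
$$K(t,\sigma)=A_0(t)+\sum_{n=1}^{n_0}\Big(A_n(t)\sigma^n+\bar A_n(t)\big(\Pi(t)/\sigma\big)^n\Big),$$
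where the $A_n$ are polynomials, $A_0$ is real, and $\bar A_n$ has the conjugate coefficients. Assume that
$$d:=\max_n\,(\deg A_n+nr/2)>1 .$$
If $\gamma_c\subset K^{-1}(c)$ is a continuous family of loops over an interval of regular values, then $\oint_{\gamma_c}\omega/dK$ is not a nonzero constant.
\end{prop}

\begin{prop}\label{hastwist}
If the conditions in Theorem \ref{thm2} fail, then $H$ has a twist.
\end{prop}

We prove Proposition \ref{hastwist} in three cases.

\subsection{The case $\Dc(h)\ne0$}\label{case1}
Let $h$ be the normal form in the non-resonant case, or the second normal form under condition (a). Negative powers of $J$ are allowed. Let $D$ be the lowest homogeneous part of $\Dc(h)$. It has some weight $j\ge0$, and we set $\ell=2j+2$. By homogeneity, $D$ is nonzero at a point with $H_2=1$ and $I_1,I_2>0$.

After rescaling, each normalizing map is smooth in $\ep$ and equal to $\mathrm{id}+O(\ep)$ near the corresponding torus. Finitely many of these maps, together with symplectic polar coordinates, give \eqref{tw} with $h_\ep$ a truncation of $\ep^{-2}h(\ep^2I)$.

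\subsection{The case where (a) fails}
Divide $K$ by the largest possible power of $J$. The quotient has weight $d>1$. So the restriction of $K$ to $J=1$ is as in Proposition \ref{rigid}, with $\Pi=\Pi(1,\cdot)$.

Choose a family of regular closed level curves of $K$ in the real reduced space, away from $\sigma=0$. Their period $T(c)>0$ is a constant multiple of $\oint\omega/dK$. Hence $T'(c)\ne0$ for some $c$.

Near the corresponding torus in $\R^4$, take action-angle coordinates for the commuting pair $(J,K)$, with $A_1$ a constant multiple of $J$. Then $K=g(A_1,A_2)$, and $\partial_{A_2}g=\pm2\pi/T$ on $J=1$. Thus $\partial^2_{A_2}g\ne0$. With $\ell=\deg K-2$ we have, in normal form coordinates,
$$H^\ep=f_\ep(J)+\ep^\ell g(A)+O(\ep^{\ell+1}),\qquad f_0(J)=J .$$
This is \eqref{tw}, with $D$ a nonzero multiple of $\partial^2_{A_2}g$.

\subsection{The case where (a) holds and (b) fails}
We show that $\Dc(h)\neq0$, so that section \ref{case1} applies.

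Let $s$ be the maximum of $-a/(e-1)$ over the monomials of $R$ in \eqref{split} with $a<0$. It is attained because $a\ge-k$, and $0<s<1$ because $a+e>1$. Define
$$\nu(J^at^b\sigma^{[n]})=a+se,$$
and let $\nu$ of a series be the infimum over its monomials. All monomials of $t+R$ have $\nu\geq s$. Equality holds for $t$ and for a finite nonempty set of monomials of $R$, all with $e>2$. Denote by $K_0$ the sum of the terms with $\nu=s$.

Since $\nu(J)>\nu(t)$, the part of $\Pi(J,t)$ with the least $\nu$ is $\Pi(0,t)$. Hence $\nu(\{F,G\})\ge\nu(F)+\nu(G)-s$, and the terms realizing equality are computed with the relation $\sigma\bar\sigma=\Pi(0,t)$. By induction, all the generators $\chi$ of section \ref{second} have $\nu\ge s$, and so does $g$. Moreover, the parts with $\nu=s$ of the generators transform $K_0$ into the part $g_0$ of $g$ with $\nu=s$, brackets being computed with that relation.

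In these parts the power of $J$ is determined by $e$, so we may omit it, and weight larger than $1$ means $e>1$. We regard them as functions on $Y$ by putting $\bar\sigma=\Pi(0,t)/\sigma$.

Suppose that $g_0=t$. For small $c>0$ substitute $t=ct'$ and $\sigma=c^{r/2}\sigma'$. Then $K_0/c=t'+O(c^{1/2})$ is analytic in $c^{1/2}$, and $\{K_0=c\}$ contains a loop $\gamma_c$ near the circle $\{t'=1,\ |\sigma'|=1\}$. Near this circle, the flows of the generators preserve $\omega$ and are $O(c^{1/2})$-close to the identity. For any $N$, finitely many of them turn $K_0/c$ into $t'+O(c^N)$. Therefore
$$\oint_{\gamma_c}\omega/dK_0=2\pi i+O(c^N)\qquad\text{for every }N .$$
The left side is analytic in $c^{1/2}$, so it equals $2\pi i$. This contradicts Proposition \ref{rigid} with $\Pi=\Pi(0,\cdot)$.

It follows that $\partial_t^2g_0\ne0$, so $\nu(h_{tt})=k-s$. We also have
$$\nu(h_J-1)>0,\qquad \nu(h_t)\ge k,\qquad \nu(h_{Jt})\ge k-1,\qquad \nu(h_{JJ})\ge-1 .$$
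Thus $h_{tt}h_J^2$ has $\nu=k-s$, while the other two terms of $\Dc(h)$ have $\nu\geq2k-1>k-s$. Hence $\Dc(h)\ne0$, and Proposition \ref{hastwist} is proved. \qed

\section{Periodic orbits for $H$}\label{orbits}

We use Moser's small twist theorem \cite{Mo}, see also \cite{Or}. Consider an embedding of a fixed annulus into the cylinder, of the form
$$(\phi,u)\mapsto(\phi+\beta+\gamma u+\gamma F_1,\ u+\gamma F_2),\qquad \beta\in\R,\quad 0<\gamma\le1,$$
such that every essential closed curve meets its image. If $F_1,F_2$ are small enough in a certain $C^n$-norm, the bound being independent of $\beta$ and $\gamma$, then the annulus contains an invariant graph over the $\phi$-circle.

\begin{prop}\label{infinite}
If $H$ has a twist, then $\Sigma_E$ contains infinitely many periodic orbits for every small $E>0$.
\end{prop}

\begin{proof}
We work near a point where $h_0=1$ and $D\ne0$. Since $h_0=H_2\circ\Xi_0$, we may assume $\partial_{A_1}h_0\ne0$ there. The energy surface is then a graph $-A_1=F_\ep(A_2)+O(\ep^{\ell+1})$. With $\phi_1$ as time, its orbits are those of the $2\pi$-periodic Hamiltonian on the right side.

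By implicit differentiation and \eqref{tw}, $\ep^{-\ell}F''_\ep$ is smooth and nonzero at $\ep=0$. Hence $2\pi F'_\ep=\beta_\ep+\ep^\ell u(A_2)+O(\ep^{\ell+1})$, where $\beta_\ep$ is a constant and $u'\ne0$. The return map to $\{\phi_1=0\}$ is
$$(\phi_2,u)\mapsto(\phi_2+\beta_\ep+\ep^\ell u,\ u)+O(\ep^{\ell+1}).$$
It is exact symplectic, so every essential curve meets its image.

Apply the small twist theorem on two disjoint closed annuli. For every small $\ep>0$ we get two invariant curves, whose rotation numbers differ by at least a positive multiple of $\ep^\ell$. By the Poincar\'e-Birkhoff theorem, the annulus between them contains a periodic orbit for each rational rotation number in between.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
We begin with Theorem \ref{thm1}-(ii). By Borel's lemma, applied to a generating function, the formal change of coordinates is the Taylor series of a smooth local symplectomorphism $\Phi$. Choose smooth functions $\tilde a_j$ with Taylor series $a_j$ such that $\tilde a_2/\tilde a_1$ is strictly monotone for small $E>0$. This is automatic if $\theta$ is not constant. Otherwise take $\tilde a_2=(\theta+e^{-1/E^2})\tilde a_1$.

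Let $\tilde h$ solve $\tilde h=\tilde a_1(\tilde h)I_1+\tilde a_2(\tilde h)I_2$. Its small levels are ellipsoids, and all but countably many of them are irrational. The Hamiltonian $\tilde h\circ\Phi^{-1}$ has the required properties.

If the conditions in Theorem \ref{thm2} hold, $H$ is formally ellipsoidal by section \ref{normal}. If they fail, Propositions \ref{hastwist} and \ref{infinite} apply to every smooth Hamiltonian with the Taylor series of $H$. By Theorem \ref{thm1}-(ii), $H$ is then not formally ellipsoidal. This proves Theorem \ref{thm2}, and with it Theorem \ref{thm1}-(i).
\end{proof}

\section{Real-analytic Hamiltonians}\label{analytic}

In this section $H$ is real-analytic and formally ellipsoidal. After a linear symplectic change, the formal change of coordinates is tangent to the identity.

\subsection{The case where $\theta$ is rational or non-constant}
Let $F_\ep(\zeta)$, with $\zeta=z_2$, be the return map to the section $\{z_1>0\}$ of $\{H^\ep=1\}$ near $z_2=0$. It preserves area and is analytic in $(\ep,\zeta)$. Truncating the $a_j$ and a generating function of the formal change of coordinates, we obtain for every $N$
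\begin{equation}\label{model}
F_\ep=\psi_\ep\circ\mathrm{Rot}\big(2\pi\theta_N(\ep^2)\big)\circ\psi_\ep^{-1}+O(\ep^N).
\end{equation}
Here $\theta_N$ is a truncation of $\theta$. The map $\psi_\ep=\mathrm{id}+O(\ep)$ is analytic and area-preserving, and it agrees up to $O(\ep^N)$ with a formal series independent of $N$.

If $F_\ep^Q=\mathrm{id}$ on an open disk, then all orbits in $\Sigma_{\ep^2}$ are periodic. Indeed, the closed characteristics through the disk form a connected family, so they have a common action $\tau$. The time-$\tau$ map of the Reeb flow on the star-shaped analytic hypersurface $\Sigma_{\ep^2}$ is the identity on an open set, hence everywhere.

If $\theta\equiv P/Q$, then \eqref{model} gives $F^Q_\ep=\mathrm{id}+O(\ep^N)$ for all $N$. So $F_\ep^Q=\mathrm{id}$, and Theorem \ref{thm3} follows in this case. We now assume that $\theta$ is not constant.

\smallskip\noindent\emph{Convergence of $\theta$.}
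At the approximate fixed point $\psi_\ep(0)$, the function $\det(DF_\ep-\mathrm{id})$ has a finite order $m$ in $\ep$, the same for all large $N$. Substitute $\zeta=\psi_\ep(0)+\ep^{m+1}\zeta'$ and apply the implicit function theorem. This gives an analytic fixed point $\zeta(\ep)=\psi_\ep(0)+O(\ep^{N-m})$, independent of $N$. The trace of $DF_\ep$ at this point has Taylor series $2\cos2\pi\theta(\ep^2)$. A formal series with convergent square converges, so $\sin2\pi\theta$ converges too. Hence $\theta$ converges.

Each Birkhoff invariant of $F_\ep$ at $\zeta(\ep)$ is a polynomial in the multiplier $e^{2\pi i\theta}$ and finitely many Taylor coefficients, divided by a polynomial in the multiplier. So all the invariants are meromorphic in $\ep$ on one fixed disk. By \eqref{model} they vanish to infinite order at $\ep=0$, hence identically. From now on we take $\ep>0$ so small that $\theta'(\ep^2)\ne0$ and $2\theta(\ep^2)\notin\Z$.

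\smallskip\noindent\emph{Rational values.}
Let $\theta(\ep_*^2)=P/Q$. For $\ep$ near $\ep_*$, choose affine symplectic coordinates, analytic in $\ep$, in which the fixed point is $0$ and the linear part is a rotation. Let $(I,\phi)$ be symplectic polar coordinates. The linear part of $F_\ep^Q$ is the rotation by an angle $\delta(\ep)$ with a simple zero at $\ep_*$.

Suppose that $F^Q_{\ep_*}\neq\mathrm{id}$. In the group of symplectic jets of any fixed order, the exponential map is a local diffeomorphism at nilpotent elements. So, up to that order, $F^Q_\ep$ is the time-one map of a polynomial $G_\ep=\delta I+\Oc_3$ with coefficients analytic near $\ep_*$. For $\ep\ne\ep_*$ the Birkhoff invariants of $G_\ep$ vanish up to that order.

Let $n\geq3$ be the lowest degree in $G_{\ep_*}$, and work with jets of order $2n$. The terms of $G_\ep$ of degree between $3$ and $n-1$ are divisible by $\delta$. Birkhoff's procedure therefore removes them analytically in $\ep$, without changing the leading term of $G_{\ep_*}$. We arrive at
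$$G_\ep=\delta I+I^{n/2}g_\ep(\phi)+\Oc_{n+1},$$
where $g_\ep$ is real with mean value zero and $g_{\ep_*}\ne0$. By second-order averaging, the coefficient of $I^{n-1}$ in the normal form is
$$-\frac{n}{2\delta}\cdot\frac1{2\pi}\int_0^{2\pi}g_\ep^2\,d\phi+(\text{a function analytic at }\ep_*).$$
This has a pole at $\ep_*$, a contradiction. So $F_{\ep_*}^Q=\mathrm{id}$, and all orbits in $\Sigma_{\ep_*^2}$ are periodic.

\smallskip\noindent\emph{Irrational values.}
The fixed point gives a periodic orbit $\gamma_1$, and exchanging $z_1$ and $z_2$ gives $\gamma_2$. They depend smoothly on $\ep$ and are the coordinate circles at $\ep=0$. Identify $\{H^\ep=1\}$ with $\{H_2=1\}$, smoothly in $\ep$, so that they are always the coordinate circles. The vector field is then tangent to both circles and $C^1$-close to the linear one. So on their complement the two angles $\phi_1,\phi_2$ increase at rates close to $\alpha_1,\alpha_2$.

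Thus the open annulus $\{\phi_1=0\}$ has a return map. Following $\phi_2$ along orbits defines a lift $f_\ep$ to the plane, continuous in $\ep$. Let $\mathsf T$ be the deck translation, and let $\rho(\ep)$ be the rotation number of the linearized flow along $\gamma_1$, measured by $\phi_2$. It is continuous in $\ep$ and congruent to $\pm\theta(\ep^2)$ modulo $1$. When $\rho(\ep)=P/Q$, the closed orbits in the complement of the link form a connected family, so $f_\ep^Q=\mathsf T^P$.

Let $\rho(\ep)$ be irrational, and suppose there is a third periodic orbit. Then $f_\ep^n(x)=\mathsf T^mx$ for some point $x$ and integers $n\geq1$, $m$. Choose $m'/n'$, with $n'\geq 1$, strictly between $m/n$ and $\rho(\ep)$. The map $g_\ep=\mathsf T^{-m'}f_\ep^{n'}$ satisfies $g_\ep^n(x)=\mathsf T^ax$ with $a=mn'-m'n\ne0$. In particular, it does not fix $x$.

Take a small open disk $U\ni x$, disjoint from its translates. For $\ep'$ close to $\ep$ with $\rho(\ep')=P/Q$ rational, the map $g=g_{\ep'}$ satisfies
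$$g(U)\cap U=\emptyset,\qquad g^n(U)\cap\mathsf T^aU\ne\emptyset,\qquad g^Q=\mathsf T^b,$$
where $b=Pn'-m'Q$ and $ab<0$. Moving $|b|$ times by $\mathsf T^a$ and then $|a|$ times by $\mathsf T^b$ gives a closed chain of translates of $U$. These disks are pairwise equal or disjoint, each is disjoint from its image, and each has a forward iterate meeting the next one. By Franks' lemma \cite[Proposition 1.3]{Fr}, an orientation-preserving plane homeomorphism with such a chain has a fixed point. This contradicts $g^Q=\mathsf T^b$, and proves Theorem \ref{thm3} for non-constant $\theta$.

\subsection{The case where $\theta$ is an irrational constant}
By \eqref{ell}, the normal form is now $f(H_2)$ for a formal series $f(u)=u+\cdots$. The volume enclosed by $\Sigma_E$ is analytic at $E=0$ by the analytic Morse lemma. Its Taylor series is a constant multiple of $f^{-1}(E)^2$, so $f^{-1}$ converges. Replacing $H$ by $f^{-1}\circ H$, we may assume that the normal form is $H_2$.

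We use the norm $|z|=H_2(z)^{1/2}$ on $\R^4$ and its Hermitian extension to $\C^4$. Let $B_\varrho$ be the closed real ball of radius $\varrho$, and let $D_w$ be the complex $w$-neighborhood of $B_1$. The letters $C,c$ denote positive constants depending only on $\alpha=(\alpha_1,\alpha_2)$. All Hamiltonians and maps below are real on real points.

We say that $H$ is \emph{$M$-linear} if its normal form is $H_2$ and $H-H_2=\Oc_3$ is holomorphic on $D_{1/M}$ and bounded there by $e^{-M^2}$.

\begin{prop}\label{step}
There is $M_0$ with the following property. If $H$ is $M$-linear and $M\ge M_0$, then there are $M'\geq e^M$ and a holomorphic symplectic map $\Psi=\mathrm{id}+\Oc_2:D_{1/M'}\to D_{1/M}$, injective on $B_1$, such that $\|D\Psi\|\le M'$ and $H\circ\Psi$ is $M'$-linear.
\end{prop}

\begin{proof}[End of the proof of Theorem \ref{thm3}]
After rescaling, $H$ is $M_0$-linear. Iterating Proposition \ref{step} gives $M_n\to\infty$ and embeddings $\Psi_n$ of $B_1$ such that $H\circ\Psi_n$ is $M_n$-linear and $\|D\Psi_n\|\le M_1\cdots M_n\leq M_n^2$. Since $H\circ\Psi_n>1/2$ on $\partial B_1$, the image of $\Psi_n$ contains $\Sigma_E$ for $E\le1/2$. On $B_1$, the vector fields of $H\circ\Psi_n$ and $H_2$ differ by $O(\ep_n)$, where $\ep_n=M_ne^{-M_n^2}$.

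Let $\gamma\subset\Sigma_E$ be an orbit of period $\tau$. As $\alpha_2/\alpha_1\notin\Q$, there is $j$ with $e^{i\alpha_j\tau}\ne1$. Comparison with the linear flow shows that $|z_j|=O(\ep_n)$ on $\Psi_n^{-1}(\gamma)$. It then shows that this curve is at Hausdorff distance $O(\ep_n)$ from the circle $\{z_j=0,\ H_2=E\}$. The constants depend on $\gamma$ but not on $n$.

Two orbits with the same $j$ are therefore at distance $O(M_n^2\ep_n)$ from each other for every $n$, so they coincide. Hence $\Sigma_E$ has at most two periodic orbits, and exactly two by \cite{We}.
\end{proof}

To prove Proposition \ref{step} we need three standard estimates for a holomorphic function $g$.
\begin{itemize}
\item[(E1)] Let $w\le1$. If $|g|\le1$ on the $w$-neighborhood of $[-1,1]\subset\C$ and $g$ vanishes to order $n$ at $0$, then $|g|\le\exp(-ne^{-C/w})$ on the $w/2$-neighborhood.
\item[(E2)] Let $|g|\le A$ on the complex ball of radius $w$ about $x\in\R^4$. If $|g|\le a\le A$ at its real points, then $|g(z)|\le a(A/a)^{C|z-x|/w}$.
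\item[(E3)] If in (E2) the bound $|g|\le a$ is known only on a subset of the real ball of radius $w/8$ that fills a fixed fraction of its measure, then $|g(z)|\le Ca^cA^{1-c}$ for $|z-x|\le cw$.
\end{itemize}
The first follows from Harnack's inequality for the Green function, and the second from the two-constants theorem on half-disks. The third is the propagation of smallness from sets of positive measure \cite{Ves}, followed by (E2).

Let $H$ be $M$-linear with $M$ large, and put
$$\eta=e^{-M^2},\qquad \Lambda=\lceil e^{M^{3/2}}\rceil .$$
The \emph{harmonic} $k\in\Z^2$ of a function is the sum of its terms $z^a\bar z^b$ with $a-b=k$. The next lemma is resonant averaging as in \cite{Po}, with attention to the order of vanishing.

\begin{lem}\label{average}
Let $\Lambda\le N\le\eta^{-1/100}$, and let $\Mc\subset\Z^2$ be a subgroup such that $|k\cdot\alpha|\ge\eta^{1/2}$ for all $k\notin\Mc$ with $|k|\le N$. Then there is a holomorphic symplectic map $\Phi=\mathrm{id}+\Oc_2:D_{1/(2M)}\to D_{1/M}$, with $\|D\Phi-\mathrm{id}\|\le\frac12$, such that
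$$H\circ\Phi=H_2+Z+R',\qquad |Z|\le\eta^{1/2},\qquad |R'|\le e^{-\sqrt N},$$
where $Z=\Oc_3$ has only harmonics in $\Mc$ and $R'=\Oc_N$.
\end{lem}

\begin{proof}
Let $P$ be the projection onto the harmonics $k\notin\Mc$ with $|k|\le N$. Its norm on each $D_w$ is at most $CN^2$. We perform $N$ steps, each reducing the width by $1/(4MN)$.

Given $H_2+R_j$ with $|R_j|,|PR_j|\le CN^2\eta$, solve the homological equation that cancels $PR_j$. The solution satisfies $|\chi_j|\le CN^2\eta^{-1/2}|PR_j|$. After its time-one map, $R_{j+1}-(R_j-PR_j)$ is an integral along the flow of brackets of $\chi_j$ with $R_j$ and $PR_j$. By Cauchy's estimates it is at most $CM^2N^6\eta^{1/2}|PR_j|$, and it vanishes at $0$ to higher order than $PR_j$.

Hence $|PR_{j+1}|\le|PR_j|/e$. The bounds on $R_j$ persist, the composed map is $C^1$-close to the identity, and $PR_N=\Oc_N$ is at most $e^{-N}$. Rotation by imaginary angles shows that the harmonic $k$ of $R_N$ is at most $e^{-c|k|/M}$ on $D_{1/(2M)}$. It also vanishes to order $|k|$. Take for $Z$ the sum of the harmonics of $R_N$ in $\Mc$, which is an average of $R_N$ over a group of rotations.
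\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
\emph{No near resonance.} Suppose that $|k\cdot\alpha|\ge\eta^{1/2}$ for $0<|k|\le\Lambda$. Apply Lemma \ref{average} with $N=\Lambda$ and $\Mc=0$. By uniqueness of the normal form, $Z=\Oc_N$. Apply (E1) along real lines through $0$, and then (E2). This gives $|Z|\le e^{-\sqrt\Lambda}$ on $D_{c/M}$, and we can take $\Psi=\Phi$ and $M'=\Lambda^{1/5}$.

\smallskip\noindent\emph{Moments at a near resonance.} Otherwise there are coprime $1\le p,q\le\Lambda$ such that
$$H_2=L+\delta I_1,\qquad L=\frac{\alpha_2}{q}(pI_1+qI_2),\qquad 0<|\delta|<\eta^{1/2}.$$
Put $\Omega=\Lambda^{b}$ and $N=\Omega^3$. The integer $b\geq3$ will be chosen depending only on $\alpha$, and $M_0$ after it. For $k\notin\Mc:=\Z(-q,p)$ with $|k|\le N$ we have $|k\cdot\alpha|\ge\alpha_2/q-N|\delta|\geq\eta^{1/2}$. Lemma \ref{average} gives
$$H\circ\Phi=L+G+R',\qquad G=\delta I_1+Z,\qquad \{L,G\}=0 .$$

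Let $\Ec$ be the smallest sublevel set of $L$ containing $B_1$, so that $\Ec\subset B_{1+C|\delta|}$. Let $S=\partial\Ec$, and let $\mu$ be the Liouville probability measure on $S$. For a function $g=\Oc_2$, write $g_\lambda(z)=\lambda^{-2}g(\lambda z)$. Consider
$$m_j(\lambda)=\int_S\big(G_\lambda^j-(\delta I_1)^j\big)\,d\mu .$$
These functions are holomorphic and bounded by $1$ on the $1/(4M)$-neighborhood of $[-1,1]$.

Birkhoff's procedure for $L+G$ uses only generators with harmonics in $\Mc$, and their flows preserve $L$. Since $R'=\Oc_N$ and the normal form of $H$ is $H_2$, we get a symplectic germ that preserves $L$ and takes $G$ to $\delta I_1+\Oc_N$. It preserves the Liouville measure on the small levels of $L$. So $m_j$ vanishes to order $N-2$ at $0$. No bound on the domain of this germ is needed. By (E1) and Cauchy's estimate,
\begin{equation}\label{mom}
|m_j(\lambda)|+|m_j'(\lambda)|\le e^{-\sqrt N}\qquad\text{for all }j\geq1\text{ and }0\le\lambda\le1+\tfrac1{10M}.
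\end{equation}
For such $\lambda$, the function $G_\lambda$ is $1$-Lipschitz on $S$. Hence $a=\max_S|G_\lambda|$ satisfies
\begin{equation}\label{sup}
c\,a^3(a/2)^j\le\int_SG_\lambda^j\,d\mu\le(C|\delta|)^j+e^{-\sqrt N}\qquad\text{for even }j .
\end{equation}

\smallskip\noindent\emph{The range $|\delta|\le e^{-\Lambda}$.} With $j=2$ in \eqref{sup} we get $|Z|\le Ce^{-2\Lambda/5}$ on $B_{1+1/(10M)}$. By (E2), $|Z|\le Ce^{-\Lambda/5}$ on $D_{c/M}$. Again we take $\Psi=\Phi$ and $M'=\Lambda^{1/5}$.

\smallskip\noindent\emph{The range $|\delta|>e^{-\Lambda}$.} With $j=2\Lambda$ in \eqref{sup} we get $a\le C|\delta|$. The function $\kappa=G/\delta=I_1+\Oc_3$ is thus bounded by $C$ on $B_{1+1/(10M)}$, and by $e^\Lambda$ on $D_{1/(2M)}$. By (E2), it is bounded by $C$ on the complex $\Lambda^{-2}$-neighborhood of $\Ec$. Write $\dot\kappa_\lambda=\partial_\lambda\kappa_\lambda$. Using \eqref{mom}, we have for $0\le\lambda\le1$ and $0\le j\le\Omega$
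\begin{equation}\label{hyp}
\max_S|\kappa_\lambda|\le C,\qquad\Big|\int_S(\kappa_\lambda^j-I_1^j)\,d\mu\Big|\le e^{-\Omega},\qquad \Big|\int_S\dot\kappa_\lambda\kappa_\lambda^j\,d\mu\Big|\le e^{-\Omega}.
\end{equation}
Lemma \ref{linearize} below provides a constant $C_*$ and a map $\Theta$. Choose $b\geq3C_*+1$. Then $\Psi=\Phi\circ\Theta$ and $M'=2\Lambda^{C_*}$ have the required properties.
\end{proof}

\subsection{Linearization from the moments}

\begin{lem}\label{linearize}
Let $\kappa=I_1+\Oc_3$ commute with $L$, be holomorphic and bounded by $C$ on the $\Lambda^{-2}$-neighborhood of $\Ec$, and satisfy \eqref{hyp}. There is $C_*\geq2$, depending only on $\alpha$, such that the following holds if $\Lambda$ is large and $\Omega\geq\Lambda^{C_*}$. There is a holomorphic symplectic embedding $\Theta=\mathrm{id}+\Oc_2$ of the $\Lambda^{-C_*}$-neighborhood of $\Ec$ into the $\Lambda^{-2}$-neighborhood, with
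$$L\circ\Theta=L,\qquad \|D\Theta\|\le\Lambda^{C_*},\qquad |\kappa\circ\Theta-I_1|\le\exp(-\Omega\Lambda^{-C_*}).$$
\end{lem}

\begin{proof}
Call a quantity \emph{tame} if it is at most $\Lambda^C$, and \emph{negligible} if it is at most $\exp(-\Omega\Lambda^{-C})$. A tame neighborhood is a complex neighborhood of width $\Lambda^{-C}$. Only finitely many exponents $C$ occur, none depending on $\Omega$, and $C_*$ is taken much larger than all of them. In particular, a negligible quantity stays negligible after multiplication by $\exp(\Lambda^C)$. By Taylor's formula, $\kappa_\lambda$ and $\dot\kappa_\lambda$ are tame on a tame neighborhood of $\Ec$.

The measure $(I_1)_*\mu$ has a constant density $\rho_0$ on the interval $I_1(S)$. Expanding the exponential and using \eqref{hyp}, we find that
\begin{equation}\label{fourier}
\int_S(e^{i\xi\kappa_\lambda}-e^{i\xi I_1})\,d\mu\quad\text{and}\quad\int_S\dot\kappa_\lambda e^{i\xi\kappa_\lambda}\,d\mu\quad\text{are negligible for }|\xi|\le c\Omega .
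\end{equation}
Testing with a Fej\'er kernel gives
\begin{equation}\label{sublevel}
\mu\{|\kappa_\lambda-v|\le\tau\}\le C\tau\qquad\text{for all }v\in\R,\text{ whenever }1/\tau\text{ is tame}.
\end{equation}

\smallskip\noindent\emph{Step 1. Critical circles.}
We restrict $\kappa_\lambda$ to $S$, and further to a small disk orthogonal to $X_L$ through a given point. Let $A\ge1$ be a tame bound for its $C^3$-norm, and put $\beta=cA^{-2}$.

Suppose that $|d\kappa_\lambda|\le\beta^2$ at the point and that the Hessian on the disk has an eigenvalue of modulus at most $\beta$. Take a rectangle with side $\beta$ along the eigenvector and side $\beta^{3/2}$ across it. On this rectangle $\kappa_\lambda$ varies by at most $CA\beta^3$. By invariance under $X_L$ and \eqref{sublevel}, $\beta^{5/2}\le CA\beta^3$. This is false if $c$ is small.

So the inverse Hessian is bounded by $1/\beta$ wherever $|d\kappa_\lambda|\le\beta^2$. All critical circles are therefore nondegenerate for all $\lambda\in[0,1]$, and their number does not depend on $\lambda$. Since $\kappa_0=I_1$, there are exactly two, a minimum and a maximum. In particular, the regular levels are connected.

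By Newton's method, a point with $|d\kappa_\lambda|\le c\beta^2/A$ lies within $C|d\kappa_\lambda|/\beta$ of one of the two circles. With $\Delta=\min(\kappa_\lambda-\min\kappa_\lambda,\ \max\kappa_\lambda-\kappa_\lambda)$, Taylor's formula now gives
\begin{equation}\label{speed}
\Lambda^{-C}\Delta\le|d\kappa_\lambda|^2\le\Lambda^C\Delta\qquad\text{on }S .
\end{equation}
The bound on the inverse Hessian persists, up to factors of $2$, under negligible $C^3$-perturbations. Hence \eqref{speed} also holds for every $X_L$-invariant function negligibly $C^3$-close to $\kappa_\lambda$.

\smallskip\noindent\emph{Step 2. Tame flows.}
Let $\chi_t=\Oc_2$, for $t$ in a subinterval $[0,t_1]$ of $[0,2\pi]$, commute with $L$ and be tame on a tame neighborhood of $\Ec$. Suppose that
$$\partial_t\kappa_{\lambda(t)}+X_{\chi_t}\kappa_{\lambda(t)}$$
is negligible there, for some smooth path $\lambda(t)$ in $[0,1]$. We claim that the flow $\psi_t$ of $\chi_t$ is defined on a tame neighborhood of $\Ec$ and has tame derivative there.

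The hypotheses hold uniformly after any rescaling $g\mapsto g_s$ with $0<s\le1$. So, to bound $D\psi_t$ on $\Ec$, it suffices to do it on $S$. By Gronwall's inequality, the $C^3$-norms of $\psi_t^{\pm1}$ are at most $\exp(\Lambda^C)$. Hence $u_t=\kappa_{\lambda(0)}\circ\psi_t^{-1}$ is negligibly $C^3$-close to $\kappa_{\lambda(t)}$, and satisfies \eqref{speed}. Its function $\Delta$ is constant along trajectories. Therefore $|d(u_t|_S)|$ changes only by a tame factor along each noncritical trajectory.

Along such a trajectory, $D\psi_t$ preserves the full flag
$$\R X_L\subset\R X_L+\R X_{u_t}\subset TS\subset\R^4 .$$
In an adapted orthonormal frame, the linearized equation is triangular. Its coefficients are bounded by $C\|D^2\chi_t\|$, because the motion of the frame contributes only an antisymmetric matrix. The flow preserves $X_L$, $dL$ and the area form of $TS/\R X_L$, and it takes $X_{u_0}$ to $X_{u_t}$. So the diagonal entries of the fundamental solution and their inverses are tame. Successive integration shows that all entries are tame. By continuity, $D\psi_t$ is tame on all of $\Ec$, and so is its inverse, since it is symplectic.

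Finally, write a complex trajectory as a real one plus a deviation. The deviation solves the linearized equation up to a quadratic error with tame coefficient. Variation of constants proves the claim on a sufficiently thin tame neighborhood.

\smallskip\noindent\emph{Step 3. Averages along the flow.}
By Step 2 with constant $\lambda$, the flow $\varphi^t_\lambda$ of $\kappa_\lambda$ has tame derivative on a tame neighborhood for $0\le t\le2\pi$. Thus
$$e_\lambda=\frac1{2\pi}\int_0^{2\pi}\dot\kappa_\lambda\circ\varphi_\lambda^t\,dt$$
is holomorphic and tame on a neighborhood of $\Ec$ of some width $w=\Lambda^{-C}$. We show that it is negligible on a smaller tame neighborhood.

Call $v\in\kappa_\lambda(S)$ \emph{good} if it is at distance at least $w^5$ from the endpoints of both $\kappa_\lambda(S)$ and $I_1(S)$. Modulo the flow of $L$, the level $\{\kappa_\lambda=v\}\cap S$ is a single closed orbit, of period $T(v)$, say. For $g=1$ and $g=\dot\kappa_\lambda$, the measure $(\kappa_\lambda)_*(g\mu)$ has density
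\begin{equation}\label{density}
\rho_g(v)=\frac{q\rho_0}{2\pi}\int_0^{T(v)}g\circ\varphi_\lambda^t\,dt .
\end{equation}
Indeed, $\mu$ projects to a multiple of the reduced area, and the constant is found from the function $I_1$, whose reduced period is $2\pi/q$.

By \eqref{speed}, the field $W=\nabla\kappa_\lambda/|\nabla\kappa_\lambda|^2$ on $S$ has a tame holomorphic extension to a tame neighborhood of a good level. The number $\rho_g(v+x)$ is the integral over that level of the pullback of $g\,\iota_W\mu$ by the time-$x$ map of $W$. For some $\tau=\Lambda^{-C}$ and all complex $|x|\le2\tau$, the Jacobian of this map is within $1/2$ of $1$. So $\rho_g$ extends holomorphically to this disk and is bounded there by $\Lambda^C\rho_1(v)$. Since the total mass is $1$, we also get $\rho_1(v)\le1/\tau$. Finally, $\rho_1(v)\ge\Lambda^{-C}$, because the level contains a disk of radius $\Lambda^{-C}$.

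Let $\mathfrak m$ be either $(\kappa_\lambda)_*\mu-(I_1)_*\mu$ or $(\kappa_\lambda)_*(\dot\kappa_\lambda\mu)$. Integrate it against the translate by $v$ of
$$k_a(x)=\frac{\sin ax}{\pi x}\,e^{-ax^2},\qquad a=c\Omega/2,$$
with $c$ as in \eqref{fourier}. The Fourier transform of $k_a$ is the indicator function of $[-a,a]$ convolved with a Gaussian of variance $2a$. Its integral outside $[-2a,2a]$ is negligible. By \eqref{fourier}, the integral against $\mathfrak m$ is negligible.

On the other hand, the part $|x|\geq\tau$ of this integral is negligible. On $[-\tau,\tau]$, split the sine into exponentials and move the two contours to the upper and lower semicircles. There $|e^{\pm iax-ax^2}|\le e^{-a\tau^2}$, respectively. The residue at $0$ contributes the density of $\mathfrak m$ at $v$, which is therefore negligible.

Since $\rho_1(v)\geq\Lambda^{-C}$, it follows that $v\in I_1(S)$, and that $\rho_1(v)-\rho_0$ and $\rho_{\dot\kappa_\lambda}(v)$ are negligible. By \eqref{density}, $qT(v)-2\pi$ is negligible, and so is $e_\lambda$ on every good level.

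By \eqref{sublevel}, the remaining levels have $\mu$-measure at most $Cw^5$. Since $e_\lambda(sz)=s^3e_{s\lambda}(z)$, the function $e_\lambda$ is negligible on $\Ec$ outside a set of Lebesgue measure $Cw^5\ll w^4$. By (E3), it is negligible on the complex $cw$-neighborhood of $\Ec$.

\smallskip\noindent\emph{Step 4. Moser's path method.}
Define
$$\chi_\lambda=\frac1{2\pi}\int_0^{2\pi}(t-2\pi)\,\dot\kappa_\lambda\circ\varphi_\lambda^t\,dt .$$
This function is $\Oc_3$, commutes with $L$ and is tame on a tame neighborhood. Integration by parts gives $X_{\kappa_\lambda}\chi_\lambda=\dot\kappa_\lambda-e_\lambda$, that is,
$$\dot\kappa_\lambda+X_{\chi_\lambda}\kappa_\lambda=e_\lambda .$$
By Steps 2 and 3, the flow $\Theta_\lambda$ of $\chi_\lambda$, $0\le\lambda\le1$, has tame derivative on a tame neighborhood of $\Ec$. Shrinking this neighborhood, we may assume that its trajectories stay where $e_\lambda$ is negligible. Then $\kappa\circ\Theta_1-I_1=\int_0^1e_\lambda\circ\Theta_\lambda\,d\lambda$ is negligible, and we take $\Theta=\Theta_1$.
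\end{proof}

\section{The H\'enon-Heiles family}\label{HH}

In \cite{GLS}, the H\'enon-Heiles system is treated by means of its $\Z_3$-symmetry. It is the member $b=-1/3$ of the following family, for which no symmetry is needed.

\begin{thm}
Let $b\in\R$, and let $H=\frac12(|y|^2+|x|^2)+x_1^2x_2+bx_2^3+\Oc_5$ be smooth. Then $\Sigma_E$ contains infinitely many periodic orbits for every small $E>0$.
\end{thm}

\begin{proof}
The normal form has no cubic term. Along a solution of the linear system, split the gradient of the cubic potential into its mean value $F_0$ and its second harmonic $F_2$. Second-order averaging gives the quartic term $K=-\frac12|F_0|^2+\frac16\langle|F_2|^2\rangle$, where $\langle\cdot\rangle$ is the time average. With $\sigma=z_2\bar z_1$, this is
$$K=-\tfrac5{12}I_1^2-\big(3b+\tfrac23\big)I_1I_2-\tfrac{15}4b^2I_2^2+\tfrac{b-2}{16}(\sigma^2+\bar\sigma^2).$$
If $K$ is divisible by $H_2$, then $b=2$ and the first three terms vanish for $I_2=-I_1$. But for $b=2$ they add up to $-\frac{35}4I_1^2$. So condition (a) of Theorem \ref{thm2} fails for every $b$, and Theorem \ref{thm1} applies.
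\end{proof}

\appendix

\section{Periods of polynomials on the reduced spaces}

We prove Proposition \ref{rigid} by continuing the period to large values of $K$. Complex continuation of periods is a familiar tool for isochronous centers \cite{Ga}, and the relation between periods and the size of sublevel sets is classical \cite{AGV}. The point here is that the reality of $K$ limits the multiplicity of its zeros at infinity.

For $(t,\sigma)\in Y$, let $\sigma_*$ be a point nearest to $\sigma$ among $0$ and the zeros of $K(t,\cdot)$. Put $\delta=|\sigma-\sigma_*|/|\sigma|\le1$.

\begin{lem}\label{thin}
There are constants $t_0,C$ such that $|t|\,\delta\le C|K(t,\sigma)|^{1/d}$ whenever $|t|\ge t_0$.
\end{lem}

\begin{proof}
We may assume $A_{n_0}\ne0$, so that $n_0\le2d/r\le d$. Put $t=\tau^2$, $\sigma=\tau^ru$ and $P_\tau(u)=\tau^{-2d}K$. As $\tau\to\infty$, the Laurent polynomial $P_\tau$ tends to
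$$P(u)=b_0+\sum_{n=1}^{n_0}\big(b_nu^n+\bar b_n(\pi_0/u)^n\big)\not\equiv0 .$$
Here $\pi_0$ is the leading coefficient of $\Pi$, and $b_n$ is the coefficient of $t^{d-nr/2}$ in $A_n$, taken to be zero if this exponent is not an integer.

Regard $u^{n_0}P$ as a form of degree $2n_0$ on the Riemann sphere. We claim that each of its zeros has multiplicity $m\le d$. At $0$ and $\infty$ we have $m\le n_0$, because $u^n$ and $u^{-n}$ occur together in $P$. If $r\ge4$, the total number of zeros is $2n_0\le d$. If $r=3$, all $n$ with $b_n\ne0$ have the same parity, so the zeros are invariant under $u\mapsto-u$. If $r=2$, they are invariant under $u\mapsto\pi_0/\bar u$, where $\pi_0<0$. Neither involution has a fixed point in $\C^*$, so $m\le n_0\leq d$ in these two cases as well.

It suffices to show that $|P_\tau(u)|\geq\delta^d/C$ for large $\tau$. This is clear away from the zeros of the form. Near a zero of multiplicity $m$, we factor out the $m$ nearby zeros $u_i$ of $u^{n_0}P_\tau$. They satisfy $|u-u_i|\ge\delta|u|$ if finite, and $|1-u/u_i|\geq\delta/2$ if nonzero. Near a zero in $\C^*$, at $0$, or at $\infty$, we find that $C|P_\tau(u)|$ is at least
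$$\prod_i|u-u_i|,\qquad |u|^{-n_0}\prod_i|u-u_i|,\qquad |u|^{n_0-m}\prod_i|1-u/u_i|,$$
respectively. Each of these is at least a positive constant times $\delta^m\ge\delta^d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Suppose that the period is a constant $T\ne0$. Outside a finite set of values, $K:Y\to\C$ is a locally trivial fibration \cite{Ver}, and the period of a transported cycle is holomorphic in $c$. So for all large real $c$ we have a continuous family of homology classes in $K^{-1}(c)$ with period $T$.

By Hardt's theorem \cite[\S9.3]{BCR}, $K$ is semialgebraically trivial over some ray $[c_0,\infty)$. We can thus represent these classes by a semialgebraic family of cycles. Let $\Gamma_R$ be the compact $2$-chain they sweep out for $R\le c\le2R$. Then
\begin{equation}\label{lower}
\Big|\int_{\Gamma_R}\omega\Big|=|T|R .
\end{equation}
A semialgebraic function of $R$ grows at most polynomially. Hence $|t|$, $|\sigma|$, $1/|\sigma|$ and $1/|\sigma-\sigma_*|$ are at most $R^C$ on $\Gamma_R$, for large $R$.

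On the part where $|t|\le t_0$, write $\omega=dt\wedge d\log\sigma$. After enlarging $t_0$, the distinct zeros of $K(t,\cdot)$ are locally holomorphic functions of $t$ for $|t|\geq t_0$. Divide the rest of the chain into semialgebraic pieces, independent of $R$, on which $\sigma_*$ is continuous. On each piece $dt\wedge d\sigma_*=0$, so
$$\omega=\frac{t(\sigma-\sigma_*)}{\sigma}\;d\log t\wedge d\log(\sigma-\sigma_*).$$
By Lemma \ref{thin}, the coefficient is at most $CR^{1/d}$ in modulus.

In both cases the wedge product is a sum of terms $df\wedge dg$ with coefficients of modulus one. Each of $f,g$ is a bounded real or imaginary part of $t$, or the argument or the logarithm of the modulus of a semialgebraic function. The map $(f,g)$ has a uniformly bounded number of isolated preimages, and its image has area at most $C(\log R)^2$. The area formula gives
$$\Big|\int_{\Gamma_R}\omega\Big|\le CR^{1/d}(\log R)^2 .$$
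Since $d>1$, this contradicts \eqref{lower} for large $R$.
\end{proof}

\end{document}
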